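\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\ZPP}{\mathsf{ZPP}}
\newcommand{\SharpP}{\mathsf{\#P}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title{Computational Complexity of\\ Optimal Mechanisms for One Additive Buyer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller offers several items to one additive buyer whose values are independent, each supported on two rational numbers. Daskalakis, Deckelbaum and Tzamos proved in 2014 that finding a revenue-optimal randomized mechanism is $\SharpP$-hard, whereas the known upper bound is exponential time. We close this gap. Deciding whether a given revenue can be achieved is $\EXP$-complete, and hence impossible in polynomial time, with no unproved assumption. It is also $\EXP$-hard to tell whether optimal mechanisms give a specified item to a specified type of buyer. Unless $\EXP\subseteq\Ppoly$, optimal mechanisms cannot be carried out by circuits of polynomial size.
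\end{abstract}

\section{Introduction}

Let $I$ be a finite set of items, and let $\mathbf v\in\R^I$ be the random vector of a buyer's values for them. Her value for a set of items is the sum of its values. A \emph{mechanism} assigns to each $\mathbf v$ in the support a vector $x(\mathbf v)\in[0,1]^I$ of allocation probabilities and a price $t(\mathbf v)\in\R$, subject to
\begin{equation}\label{eq:problem}
 \mathbf v\cdot x(\mathbf v)-t(\mathbf v)\ \ge\ \max\{0,\ \mathbf v\cdot x(\mathbf v')-t(\mathbf v')\}
 \qquad\text{for all }\mathbf v,\mathbf v'\text{ in the support.}
\end{equation}
Its \emph{revenue} is the expectation of $t(\mathbf v)$, and $\OPT$ denotes the largest possible revenue. By the revelation principle, no other selling procedure earns more. How hard is it to find $\OPT$, or to run a mechanism that attains it?

For one item, a posted price is optimal \cite{Myerson}. For several items, the answer depends on how the distribution is given (Table~\ref{table}). The problem is a linear program with $|I|+1$ variables for each point of the support, so it is easy if these points are listed. A product distribution, however, is naturally given by its marginals, and then the program has exponential size. Daskalakis, Deckelbaum and Tzamos \cite{DDT} showed that the problem is $\SharpP$-hard even if every marginal has two points. To our knowledge, no stronger lower bound has appeared for any class of explicitly given independent marginals. This leaves open whether independence allows anything essentially better than solving the whole program, such as an algorithm using polynomial space.

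\begin{table}[ht]
\centering\small
\renewcommand\arraystretch{1.25}
\caption{Complexity of exact revenue maximization for one additive buyer}\label{table}
\medskip
\begin{tabular}{lll}
Distribution of the values & Upper bound & Lower bound\\ \hline
support listed point by point & polynomial time \cite{CDW} & ---\\
i.i.d., marginal of bounded support size & polynomial time \cite{DW} & ---\\
i.i.d., any finite marginal & exponential time & $\SharpP$-hard \cite{LLW}\\
independent, two values per item & exponential time & $\SharpP$-hard \cite{DDT}\\
 & & $\EXP$-hard (Theorems \ref{thm:revenue}, \ref{thm:allocation})
\end{tabular}
\end{table}

We show that exponential time is the right answer. By an \emph{instance} we mean a list of independent marginals, each supported on two positive rationals with rational probabilities. All numbers are written in binary.

\begin{theorem}\label{thm:revenue}
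Given an instance and a rational number $R$, it is $\EXP$-complete to decide whether $\OPT\ge R$.
\end{theorem}

In particular, for some $\gamma>0$, no algorithm decides this on all inputs of length $k$ in time $O(2^{k^\gamma})$. A seller may not care about the number $\OPT$, as long as she knows what to do with the buyer in front of her. This is no easier.

\begin{theorem}\label{thm:allocation}
Suppose we are given an instance, an item $i$ and a point $\mathbf v$ of the support, with the promise that either $x_i(\mathbf v)=0$ in all optimal mechanisms or $x_i(\mathbf v)=1$ in all optimal mechanisms. It is $\EXP$-hard to decide which is the case.
\end{theorem}

This is the promise problem shown to be $\SharpP$-hard in \cite[Theorem~1]{DDT}. It follows that no deterministic polynomial-time algorithm computes optimal allocation probabilities, and that sampling an optimal allocation in expected polynomial time would imply $\ZPP=\EXP$.

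Lower bounds at the level of $\SharpP$ are also known for optimal lotteries for a unit-demand buyer \cite{CDOPSY} and for optimal deterministic mechanisms for an additive buyer \cite{CMPY}. On the positive side, the better of selling the items separately and selling them as one bundle earns a constant fraction of $\OPT$ \cite{BILW}. Our theorems concern exact optimality: in the negative instances, $R-\OPT$ may be doubly exponentially small. In Section~\ref{sec:other} we treat the size of optimal mechanisms and the case of several buyers.

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$, and $K+j$, $K-j$ for adding and removing an element. For a vector $w$ and a set $K$ of indices, $w(K)$ is the sum and $w^K$ the product of the entries indexed by $K$. For $S\subseteq[n]$, the letter $s$ always denotes the integer $\sum_{i\in S}2^{i-1}$. A set function $u$ is \emph{supermodular} if its \emph{second differences} $u(K+i+j)-u(K+i)-u(K+j)+u(K)$, for distinct $i,j\notin K$, are nonnegative. For a language $\cL$, we put $\cL(X)=1$ if $X\in\cL$ and $\cL(X)=0$ otherwise.

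\section{Exponential Time and Linear Inequalities}\label{sec:exp}

The class $\EXP$ consists of the languages decidable in deterministic time $2^{k^{O(1)}}$ on inputs of length $k$. Hardness refers to polynomial-time many-one reductions. The time bound stated after Theorem~\ref{thm:revenue} holds for every $\EXP$-hard problem, by the time hierarchy theorem \cite{HS}.

We use the usual computation table of a one-tape machine for a language in $\EXP$. It has exponentially many rows and columns. Each entry in its top row or side margins can be computed in polynomial time from the input and the position. Each other entry is a fixed function of three entries in the preceding row. One specified entry holds either an accepting or a rejecting symbol.

We also need two standard facts. The first is the basis of exact penalty methods (cf.\ \cite{MM}).

\begin{lemma}\label{lem:penalty}
There is a polynomial $p$ with the following property. Let $\Phi$ be a nonempty polyhedron and $G$ a linear form, given by rational data of total length at most $k$, with $G\le G^*$ on $\Phi$. If a point violates each constraint of $\Phi$ by at most $\delta$, then $G\le G^*+2^{p(k)}\delta$ at that point.
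\end{lemma}

\begin{proof}
The dual of the problem of maximizing $G$ over $\Phi$ has an optimal solution of length polynomial in $k$ \cite[Chapter~10]{Schrijver}. Add up the constraints with these multipliers.
\end{proof}

\begin{lemma}\label{lem:contraction}
A rational system $\mathbf r=\mathbf r_0+B\mathbf r+\mathbf r_1$ with $\|B\|_\infty\le1/2$ has a unique solution. It can be computed in polynomial time, and
$\|\mathbf r-\mathbf r_0\|_\infty\le2(\|B\|_\infty\|\mathbf r_0\|_\infty+\|\mathbf r_1\|_\infty)$.
\end{lemma}

\begin{proof}
The matrix $1-B$ has an inverse of norm at most $2$, and $\mathbf r-\mathbf r_0=(1-B)^{-1}(B\mathbf r_0+\mathbf r_1)$.
\end{proof}

\section{Mechanisms for Two-Point Distributions}\label{sec:mech}

We describe item $i$ by three positive rationals $d_i$, $\alpha_i$, $q_i$. Its \emph{low} value is $\alpha_id_i$, its \emph{high} value is $(\alpha_i+1)d_i$, and it is low with probability $q_i/(1+q_i)$. A \emph{type} is the set $L\subseteq I$ of low items. It has probability $p_0q^L$, where $p_0=\prod_i(1+q_i)^{-1}$.

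We specify a mechanism by the allocations $x(L)$ and the utilities $u(L)$, the latter being the left side of \eqref{eq:problem}. Then \eqref{eq:problem} says that $u\ge0$ and
\begin{equation}\label{eq:ic}
 u(L')\ge u(L)+\sum_{i\in L\setminus L'}d_ix_i(L)-\sum_{i\in L'\setminus L}d_ix_i(L)
 \qquad\text{for all }L,L'.
\end{equation}
In particular $u$ is nonincreasing, and for $i\in L$ the number
\[
 \rho_i(L)=u(L-i)-u(L)-d_ix_i(L)
\]
is nonnegative. Put
\begin{equation}\label{eq:theta}
 b_i=(1+q_i)\alpha_i,\qquad \theta=\sum_{i\in I}q_i\alpha_i-1,\qquad C_0=\sum_{i\in I}\frac{(\alpha_i+1)d_i}{1+q_i}.
\end{equation}
Both parts of the next lemma come from the analysis in \cite{DDT}. We include the short proof.

\begin{lemma}\label{lem:ddt}
\begin{enumerate}
\item[(a)] The revenue of a mechanism is at most
\[
 C_0+p_0\sum_{L\subseteq I}q^L\Bigl((\theta-b(L))\,u(L)-\sum_{i\in L}\alpha_i\rho_i(L)\Bigr),
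\]
with equality if $x_i(L)=1$ whenever $i\notin L$.
\item[(b)] Let $u\ge0$ be supermodular, with $0\le u(L-i)-u(L)\le d_i$ whenever $i\in L$. Then $u$ is the utility of a mechanism in which all $\rho_i(L)$ vanish and $x_i(L)=1$ whenever $i\notin L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Type $L$ pays
\[
 \sum_{i\notin L}(\alpha_i+1)d_ix_i(L)+\sum_{i\in L}\alpha_i\bigl(u(L-i)-u(L)-\rho_i(L)\bigr)-u(L).
\]
The expectation of the first sum is at most $C_0$, with equality in the stated case. In the expectation of the rest, $u(L)$ has the coefficient
$p_0q^L(\sum_{i\notin L}q_i\alpha_i-\alpha(L)-1)=p_0q^L(\theta-b(L))$.

(b) The two requirements determine $x$, and $x(L)\in[0,1]^I$. Supermodularity gives $u(L\cap L')\ge u(L)+\sum_{i\in L\setminus L'}d_ix_i(L)$. Also $u(L')\ge u(L\cap L')-d(L'\setminus L)$. These imply \eqref{eq:ic}.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

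The reduction has three stages. In Section~\ref{sec:cube} we encode an exponentially long computation by a \emph{cube program}: one small system of linear constraints, repeated at every vertex $S$ of a cube, where the copies interact only through monotonicity in $S$. In Section~\ref{sec:weights} we express the constraints as comparisons between a number $P$ and subset sums $w(K)$. In Section~\ref{sec:instance} we construct an instance in which the types are pairs $(S,K)$ and the intended utility is $\max\{0,P-w(K)\}$, with $P$ and $w$ depending on $S$. The theorems follow in Section~\ref{sec:finish}.

In \cite{DDT}, the instances are chosen so that the constraints \eqref{eq:ic} between types that differ in several items can be ignored. Here those constraints perform the additions. The main obstacle is that a product distribution has few parameters, and gives positive probability to many types for which we have no use. We arrange that all these types together contribute a linear function of $(P,w)$, and we cancel that function exactly.

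\subsection{Cube programs}\label{sec:cube}

\begin{definition}
A \emph{cube program} consists of an integer $n\ge1$ in unary, a cone $\cC=\{y\ge0:Ay=0\}$ given by an integer matrix $A$, three coordinates of $y$ named $o$, $z$, $c$, and a set of coordinates called \emph{visible}. We require that all points of $\cC$ satisfy
\begin{equation}\label{eq:tangent}
 c-2sz+s^2o\ \ge\ |z-so|\qquad\text{for }s=0,\dots,2^n-1.
\end{equation}
A \emph{solution} is a family of points $y(S)\in\cC$, $S\subseteq[n]$, such that $(o,z,c)=(1,s,s^2)$ at $y(S)$ and each visible coordinate is nondecreasing in $S$. It is \emph{regular} if all coordinates are at most $4^n$, and each visible coordinate is at most $1$ and supermodular in $S$.
\end{definition}

\begin{lemma}\label{lem:cube}
Let $\cL\in\EXP$. From a string $X$ and an integer $m\ge0$ in unary, one can compute in polynomial time a cube program with $n\ge m$ and a visible coordinate $v$, such that a regular solution exists and every solution satisfies
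\begin{equation}\label{eq:output}
 v(S)=\frac{|S\cap[m]|^2+\cL(XY)}{m^2+1}.
\end{equation}
Here $Y\in\{0,1\}^m$ is the indicator string of $S\cap[m]$.
\end{lemma}

The proof uses the description of a parabola by repeated reflections \cite{KP,BFMP}, and the classical encodings of computations by Horn clauses \cite{JL} and linear inequalities \cite{DLR}.

\begin{proof}
A \emph{claim} is a statement that, for some specified $Y\in\{0,1\}^m$, a specified entry of the computation table on input $XY$ holds a specified symbol. Encode claims by strings of a common polynomial length, and regard meaningless strings as false claims. The true claims about top rows and side margins are \emph{axioms}. Let $\mathrm{acc}(Y)$ and $\mathrm{rej}(Y)$ be the claims that $XY$ is accepted and rejected. We read the indicator string of $S$ as $Y$ followed by four claims $F_0,\dots,F_3$. This determines $n$.

All variables below are nonnegative. An inequality stands for an equation with a slack variable, and a constant term stands for that multiple of $o$.

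\emph{Recovering $S$.} Take variables $z_0,\dots,z_n$ with $z_0=0$ and $z_n=z$, and impose
\[
 a_k^0=z_k-z_{k-1},\qquad a_k^1=2^k-1-z_k-z_{k-1}\quad(k\in[n]),\qquad
 c=(2^n-1)z-\sum_{k<n}2^kz_k .
\]
Fix $s$. Put $s_n=s$ and $s_{k-1}=\min\{s_k,2^k-1-s_k\}$, so that $0\le s_k<2^k$. Since
\[
 s_k(2^k-1-s_k)=s_{k-1}(2^{k-1}-1-s_{k-1})+2^{k-1}s_{k-1},
\]
we have $s^2=(2^n-1)s-\sum_{k<n}2^ks_k$. Let $\mu_k=2^k-1-2s_k$. Then $\mu_0=0$, and for $k\ge1$ the number $\mu_k$ is odd with $|\mu_k|=\mu_{k-1}+2^{k-1}$. Let $\beta_k=0$ if $\mu_k>0$ and $\beta_k=1$ if $\mu_k<0$. With $\delta_k=z_k-s_ko$, we have
\begin{equation}\label{eq:reflect}
 a_k^{\beta_k}=(-1)^{\beta_k}\delta_k-\delta_{k-1}.
\end{equation}
Multiplying by $|\mu_k|$ and summing gives
\begin{equation}\label{eq:sum}
 \sum_{k=1}^n|\mu_k|\,a_k^{\beta_k}=\mu_n\delta_n-\sum_{k<n}2^k\delta_k=c-2sz+s^2o .
\end{equation}
By \eqref{eq:reflect} and $\delta_0=0$, the left side is at least $|\delta_n|$. This proves \eqref{eq:tangent}. If $(o,z,c)=(1,s,s^2)$, then \eqref{eq:sum} forces $a_k^{\beta_k}=0$ for all $k$. Conversely, the choice $o=1$, $z_k=s_k$ gives these values of $(o,z,c)$, with $a_k^{1-\beta_k}=|\mu_k|\ge1$.

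\emph{Computing with $S$.} The bits $\beta_k$ determine $s_1,\dots,s_n$ in turn, and hence $S$. Build a polynomial-size circuit of \textsc{and} and \textsc{not} gates that computes from these bits the predicates in square brackets below, and the products of any two bits of $S$. Give each input and each gate a variable $g\le1$. Impose $g\le a_k^0$ and $1-g\le a_k^1$ for the $k$th input, $g=1-g'$ for a negation, and $g'+g''-1\le g\le\min\{g',g''\}$ for a conjunction. In every solution these variables hold the correct Boolean values. We write $[\psi]$ for the variable of the predicate $\psi$. For each $D\subseteq[n]$, the number $|S\cap D|^2$ is a sum of gate variables.

\emph{The computation.} Take variables $f_0,\dots,f_3,f_*\le1$. The \emph{block} of $f_j$ is the set of positions of $F_j$, and that of $f_*$ is $[m]$. For each of these five variables $f$, with block $D$, introduce two visible coordinates equal to
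\begin{equation}\label{eq:visible}
 \frac{|S\cap D|^2+f}{|D|^2+1}\qquad\text{and}\qquad\frac{|S\cap D|^2+1-f}{|D|^2+1}.
\end{equation}
Let $v$ be the first of these for $f_*$. Finally impose
\begin{gather*}
 f_0\le1-[F_0\text{ is an axiom}],\qquad f_j\le f_0+1-[F_j=F_0]\quad(j=1,2,3),\\
 f_0\le f_1+f_2+f_3+1-[F_0\text{ follows from }F_1,F_2,F_3\text{ by the rule of the table}],\\
 [F_0=\mathrm{acc}(Y)]-f_0\ \le\ f_*\ \le\ f_0+1-[F_0=\mathrm{rej}(Y)].
\end{gather*}

Consider a solution. Both coordinates \eqref{eq:visible} are nondecreasing, so $f$ does not change when an element outside $D$ is added to $S$. Thus $f_j$ is a function of $F_j$ alone, and $f_*$ of $Y$ alone. The constraints give $f_j(F)\le f_0(F)$ for every claim $F$. By induction on the row of the table, $f_0(F)=0$ for every true claim $F$. The last constraint then gives $f_*=\cL(XY)$, which is \eqref{eq:output}.

To obtain a solution, let $f_j$ be $0$ if $F_j$ is true and $1$ otherwise, and let $f_*=\cL(XY)$. All constraints hold, and all coordinates are at most $4^n$. In directions within $D$, the function $|S\cap D|^2$ has first differences at least $1$ and second differences $2$. A function with values in $\{0,1\}$ has first differences at least $-1$ and second differences at least $-2$. So the functions \eqref{eq:visible} are nondecreasing and supermodular, and the solution is regular.
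\end{proof}

\subsection{Simulating cube programs by subset sums}\label{sec:weights}

A \emph{weight system} has a finite set $W$ of items. Five of them, $e_0,\dots,e_4$, are \emph{fixed} and come with positive rationals $d_{e_0}=1,d_{e_1},\dots,d_{e_4}$. The others are \emph{free}, and form pairs consisting of a \emph{light} item $j$ and a \emph{heavy} item $j^*$. Whenever we write $K=J\cup E$, we mean that $J$ is the free part and $E$ the fixed part of $K\subseteq W$. The system also has three disjoint, explicitly listed families $\cP$, $\cT$, $\cR$ of subsets of $W$. A pair $(P,w)\in\R\times\R^W$ is \emph{admissible} if
\[
 w_e=d_e\ \text{ for fixed }e,\qquad w(K)=P\ \text{ for }K\in\cT,\qquad w(H)\ge P\ \text{ for }H\in\cR .
\]
The family $\cP$ will contain the sets at which the utility may be positive. Put $M=2^{2n+2}$.

\begin{lemma}\label{lem:weights}
From a cube program one can compute in polynomial time a weight system, positive integers $P_0,P_1$, a set $H_c\in\cR$, and a set $H_v\in\cP$ of light items for each visible $v$, with the following properties.
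\begin{enumerate}
\item\label{w:down} Every proper subset of a member of $\cP\cup\cT$ is in $\cP$. So is every set of at most four light items, and every set $\{j^*\}$.
\item\label{w:size} No member of $\cP\cup\cT$ contains $e_4$. The free part of a member consists of at most six light items, or of one heavy item and at most one light item.
\item\label{w:lines} We have $\{j,j^*\}\in\cT$ and $H_v+e_0\notin\cP$. Each member of $\cR$ consists of five light items.
\item\label{w:steps} Let $J$ be a set of free items. None of $J+e_1$, $J+e_2$, $J+e_3$ is in $\cT$. We have $J+e_3\in\cP$ exactly when $J$ is empty, and $J+e_2\in\cP$ exactly when $J$ is empty or a single light item. We have $J+e_1\in\cP$ if $J$ consists of at most two light items or of one heavy item, but not if it consists of a heavy and a light item.
\item\label{w:sound} For each admissible $(P,w)$ there is $y\in\cC$ with
\begin{equation}\label{eq:read}
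 o=1,\quad P=P_0+P_1(Mz+c),\quad c=w(H_c)-P,\quad v=P-w(H_v)\ \text{ for visible }v.
\end{equation}
\item\label{w:complete} For each regular solution $y$ there are admissible pairs $(P(S),w(S))$ related to $y(S)$ by \eqref{eq:read} and such that the following holds. We have $P\le2P_0$, and each $w_j$ is positive and nondecreasing in $S$. For $K\in\cP$, the function $P-w(K)$ of $S$ is nonnegative, nondecreasing and supermodular. For $K\notin\cP$, it is nonpositive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be a sufficiently large polynomial in the size of the program. Put $P_1=5\cdot2^{2\ell}$ and $P_0=2^\ell P_1$.

\emph{Step 1: equations with four or five terms.} Add the variable $\pi=2^\ell o+Mz+c$. Write each equation as an equality of two combinations with nonnegative integer coefficients. Evaluate these by copying, doubling and adding, with a new variable for each intermediate result. For a regular solution, all variables so far are at most $2^{\ell+1}$. Next, copy and double $\pi$ repeatedly to obtain $\omega=2^{2\ell}\pi$. We call $\pi$ and the variables in this last computation the \emph{chain}. All variables are nonnegative, and each equation now says that a sum of at most two distinct variables equals a variable $y_l$.

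We turn this into a system in a variable $P$ and variables $\xi_k$, $k\in V$. Each $\xi_k$ is either \emph{hidden} (required to be nonpositive), \emph{null} (required to be zero), or \emph{shown} (unrestricted). Each equation is a set $Q\subseteq V$ of size four or five, and it means
\begin{equation}\label{eq:signed}
 \sum_{k\in Q}\xi_k=(|Q|-4)P .
\end{equation}
Equations with fewer than four terms are padded with new null variables.

For each old variable $y_k$ take a hidden variable that stands for $-y_k$. Take shown copies of $o$ and of each visible coordinate, and five shown copies $\Omega_1,\dots,\Omega_5$ of $\omega$. A shown copy $\hat y_k$ is defined by the equation $\hat y_k+(-y_k)=0$. Replace an old equation $y_i+y_j=y_l$ by
\[
 \Omega_1+\xi+(-y_i)+(-y_j)=0,\qquad \Omega_1+\xi+(-y_l)=0,
\]
with a new hidden variable $\xi$, and treat shorter sums in the same way. The only equation of size five is $\Omega_1+\dots+\Omega_5=P$. Note that no equation is a subset of another. Every solution of the new system gives a point of $\cC$ with $P=5\omega$. Conversely, each point of a regular solution extends to a solution of the new system, because $\xi=y_l-\omega\le0$.

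These extensions are nearly proportional to $P$. More precisely,
\begin{equation}\label{eq:bar}
 |\xi_k-\bar\xi_kP|\le2^{\ell+1}
\end{equation}
for the following constants $\bar\xi_k\in[-1/5,1/5]$. Give the chain the values it has when $\omega=1/5$, give the other old variables the value $0$, and compute $\bar\xi$ from these by the formulas just used. With $P=1$, the vector $\bar\xi$ satisfies each equation \eqref{eq:signed} up to an error of at most $2^{-2\ell}$. Its only positive entries are those of $\Omega_1,\dots,\Omega_5$.

\emph{Step 2: items.} The light items are the pairs $(k,r)$ and $(Q,r)$, where $k\in V$, $Q$ is an equation, and $r\in[5]$. The \emph{row} of $k$ is $\{k\}\times[5]$, and the row of $Q$ is $\{Q\}\times[5]$. The $r$th \emph{column} of $Q$ consists of $(Q,r)$ and the items $(k,r)$ with $k\in Q$. Rows, columns and the pairs $\{j,j^*\}$ are called \emph{lines}. The sets $H$ and $H+e_0$, for a line $H$, are called \emph{exceptional}. Let $N=|W|$.

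We shall choose parameters $g_1,g_2,g_3$ and $g_{k,r}$ ($k\in V$, $r\in[4]$) in $[0,10^{-5}]$. Put $g_{k,5}=-\sum_{r\le4}g_{k,r}$. Given $P$ and $\xi$, define
\begin{equation}\label{eq:w}
 w_{(k,r)}=\frac{P-\xi_k}5+g_{k,r}P,\qquad w_{(Q,r)}=P-\sum_{k\in Q}w_{(k,r)},\qquad w_{j^*}=P-w_j .
\end{equation}
For free $j$, let $\chi_j$ be the value of $w_j$ at $P=1$, $\xi=\bar\xi$. Then $\chi_j\in[0.159,0.241]$ for light items, and $\chi_j\in[0.759,0.841]$ for heavy items. For the fixed items put
\[
 (\chi_{e_0},\dots,\chi_{e_4})=(0,\ 0.12+g_1,\ 0.72+g_2,\ 0.9+g_3,\ 2),\qquad d_{e_i}=\chi_{e_i}P_0\quad(i\ge1).
\]
Write $\sigma(K)=1-\chi(K)$.

\emph{Step 3: avoiding coincidences.} We choose the parameters so that
\begin{equation}\label{eq:gap}
 |\sigma(K)|\ge\Gamma:=10^{-6}N^{-7}\qquad\text{for every nonexceptional }K=J\cup E .
\end{equation}
This is automatic if $e_4\in E$ or $|J|\ge7$. If $E\subseteq\{e_0\}$, it is also automatic unless $J$ consists of five or six light items, or of one heavy and one light item. At most $N^7$ sets remain. For each of them, $\sigma(K)$ is an affine function of the parameters whose linear part has integer coefficients. We claim that it is not constant.

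This is clear if $K$ contains $e_1$, $e_2$ or $e_3$. Otherwise, first let $J$ consist of five or six light items. Let $J_r$ be the set of those with second entry $r$, and put
\[
 U_r=\sum_{(k,r)\in J_r}\mathbf 1_{\{k\}}-\sum_{(Q,r)\in J_r}\mathbf 1_Q\ \in\Z^V .
\]
The coefficient of $g_{k,r}$ in $\chi(J)$ is $U_r(k)-U_5(k)$. Suppose that all these coefficients vanish, so that $U_1=\dots=U_5$. We show that $J$ is a line.
\begin{itemize}
\item Suppose some $J_r$ is empty. Then all $U_r$ are zero. A nonempty $J_r$ must contain an item $(Q,r)$, and with each such item its whole column. Two columns have at least seven items together, so $J$ is a single column.
\item Suppose no $J_r$ is empty. At least four of them have one item, so the common vector is $\mathbf 1_{\{k\}}$ or $-\mathbf 1_Q$. Two items cannot add up to such a vector, since all equations have size four or five and none contains another. So $J$ is a row.
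\end{itemize}
Finally, if $J=\{j',j^*\}$ with $j'\ne j$, then $\sigma(J)=\chi_j-\chi_{j'}$. The corresponding differences of the vectors $U_r$ are nonzero for one or two values of $r$, so they are not all equal. This proves the claim.

Now fix the parameters one by one, each from the set $\{0,3\Gamma,6\Gamma,\dots,3N^7\Gamma\}$. When we reach the last parameter on which $\sigma(K)$ depends, at most one of these values violates \eqref{eq:gap} for $K$. Hence a suitable value always exists, and it can be found in polynomial time.

\emph{Step 4: the families.} A nonexceptional set is put in $\cP$ if $\sigma(K)>0$, and in no family otherwise. The exceptional sets are placed as follows, and those not mentioned are in no family.
\begin{itemize}
\item The columns, the pairs $\{j,j^*\}$, and the rows of equations and of null variables are in $\cT$.
\item The rows of hidden variables form $\cR$.
\item The row $H$ of each shown variable is in $\cP$. For $\Omega_1,\dots,\Omega_5$ we also put $H+e_0$ in $\cP$. For the shown copy of $o$ we put $H+e_0$ in $\cT$.
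\end{itemize}
Let $H_c$ be the row of $-c$, and $H_v$ the row of the shown copy of $v$.

Every member of $\cP\cup\cT$ has $\sigma\ge-2^{-2\ell}$, and every set with $\sigma\ge0.1$ is in $\cP$. Removing an item other than $e_0$ increases $\sigma$ by at least $0.12$. Removing $e_0$ from a member of $\cP\cup\cT$ gives a member of $\cP$ by construction. This proves the first sentence of (\ref{w:down}). The rest of (\ref{w:down})--(\ref{w:steps}) follows from the definitions and the ranges of $\chi$.

\emph{Step 5: property (\ref{w:sound}).} Let $(P,w)$ be admissible, and let $\xi_k$ be $P$ minus the weight of the row of $k$. The hidden variables are nonpositive and the null variables vanish. Adding the five columns of $Q$ and subtracting its row gives $4P=\sum_{k\in Q}(P-\xi_k)$, which is \eqref{eq:signed}. So we obtain a point of $\cC$ with $P=5\omega$. The member $H+e_0$ of $\cT$ gives $o=1$, and \eqref{eq:read} follows.

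\emph{Step 6: property (\ref{w:complete}).} Extend $y(S)$ as in Step~1, define the free weights by \eqref{eq:w}, and put $w_e=d_e$ for fixed $e$. Then $P-w(H)$ equals $\xi_k$ if $H$ is the row of a variable $k$, and it vanishes on all other lines. So the pair is admissible and satisfies \eqref{eq:read}. The function $P(S)=P_0+P_1(Ms+s^2)$ has all first and second differences at least $P_1$, and
\[
 0\le P-P_0\le2^{3n+3-\ell}P_0 .
\]
For exceptional $K$, the assertions on $P-w(K)$ now follow from Step~4 and the regularity of $y$.

Since $N$ is polynomial in $\ell$ and the size of the program, we may assume that $\Gamma2^\ell\ge2^{3n+7}$. By \eqref{eq:bar}, we have $|w_j-\chi_jP|\le2^{\ell+1}$ for free $j$. Hence $w_j$ is positive and nondecreasing. For nonexceptional $K=J\cup E$ with $|J|\le7$, we get
\[
 \bigl|P-w(K)-\sigma(K)P_0-\sigma(J)(P-P_0)\bigr|\le2^{\ell+4}.
\]
As $|\sigma(J)|\le7$, it follows from \eqref{eq:gap} that $P-w(K)$ has the sign of $\sigma(K)$. If this sign is positive, then $\sigma(J)\ge\sigma(K)\ge\Gamma$, so the first and second differences of $P-w(K)$ are at least $\Gamma P_1-4\cdot2^{\ell+4}>0$. A set with more than seven free items has $P-w(K)<0$, because its subsets of seven free items do.
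\end{proof}

\subsection{Simulating subset sums by mechanisms}\label{sec:instance}

\begin{lemma}\label{lem:instance}
There is a polynomial-time algorithm that, given a cube program, either reports correctly that it has no regular solution, or outputs an instance, a rational $R$, an item $e_0$, and a set $H_v$ of items for each visible $v$, with the following properties. The item set is a disjoint union $[n]\cup W$ with $|W|\ge5$. Write $(S,K)$ for the type $([n]\setminus S)\cup K$, where $K\subseteq W$.
\begin{enumerate}
\item[(a)] $\OPT\le R$.
\item[(b)] For every mechanism of revenue $R$ there is a solution such that $x_{e_0}(S,H_v+e_0)=v(S)$ for all $S$ and all visible $v$.
\item[(c)] If the program has a regular solution, then $\OPT=R$.
\end{enumerate}
\end{lemma}

The revenue will have two parts of very different size. The larger part is constant when each function $u(S,\cdot)$ comes from an admissible pair, and it penalizes every departure from this. The smaller part is too weak to pay for such a departure, and it selects $z=s$ and $c=s^2$. The heavy items make the smaller part independent of all other variables.

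\begin{proof}
Apply Lemma~\ref{lem:weights}, to whose properties we refer by number, and let $N=|W|$. For fixed items, $d_e$ is already defined. For all other items put $d_i=2P_0$. It remains to choose the numbers $q_i$ and $b_i$, which determine $\alpha_i$ by \eqref{eq:theta}.

Let $\eps$ be the reciprocal of a sufficiently large constant power of $N$. We call a number \emph{small} if its absolute value is at most $\eps N^{O(1)}$, where the exponent does not depend on the choice of $\eps$. We write $\approx$ between numbers whose difference is small.

\emph{Step 1: a polyhedron.} For $u\colon2^W\to\R$ and $K=J\cup E$, define
\[
 D_K(u)=\begin{cases}
 (|J|-1)u(J)+u(\emptyset)-\sum_{j\in J}u(J-j)&\text{if }E=\emptyset,\ |J|\ge2,\\
 u(K)-u(J)+d(E)&\text{if }E\ne\emptyset.
 \end{cases}
\]
Let $\mathcal D$ be the family of members of $\cP\cup\cT$ for which $D_K$ is defined. Let $\Phi$ be the set of functions $u$ that vanish outside $\cP$ and satisfy
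\begin{equation}\label{eq:Phi}
 D_K(u)=0\quad(K\in\mathcal D),\qquad D_H(u)\ge0\quad(H\in\cR).
\end{equation}
This is a polyhedron in $\R^{\cP}$ with a description of polynomial size.

For $u\in\Phi$, put $P=u(\emptyset)$, $w_j=P-u(\{j\})$ for free $j$, and $w_e=d_e$ for fixed $e$. By (\ref{w:down}) and induction on $|K|$, we have $u(K)=P-w(K)$ on $\cP\cup\cT$. For $H\in\cR$ this gives $D_H(u)=4(w(H)-P)$. So $(P,w)$ is admissible, and (\ref{w:sound}) yields a point $y\in\cC$.

Conversely, the pairs in (\ref{w:complete}) give points $u(K)=\max\{0,P-w(K)\}$ of $\Phi$. Thus, if $\Phi$ is empty, we report that there is no regular solution. Assume from now on that it is not empty.

\emph{Step 2: the probabilities.} Put $q_i=1$ for $i\in[n]$, $q_j=\eps$ for light and fixed items, and $q_{j^*}=\eps r_j$. Choose the $r_j$ so that
\begin{equation}\label{eq:twins}
 \sum_{K\in\cP,\ j^*\in K}q^K=\sum_{K\in\cP,\ j\in K}q^K\qquad\text{for every light }j .
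\end{equation}
By (\ref{w:size}), this is a linear system in the $r_j$. After division by $\eps$, the singletons contribute $r_j$ and $1$, and all other coefficients are small. Lemma~\ref{lem:contraction} gives a solution with $r_j\approx1$.

On $\Phi$ we have $w_{j^*}=P-w_j$. Substitute this in $\sum_{K\in\cP}q^K(P-w(K))$. By \eqref{eq:twins}, all light weights cancel, and therefore
\[
 \sum_{K\subseteq W}q^Ku(K)=A_1P-A_0\qquad(u\in\Phi),
\]
with computable constants $A_0$ and $A_1$. Here $A_1\ge1$, as it is the sum of $q^K$ over the members of $\cP$ without a heavy item. Define the linear forms
\[
 \Lambda(u)=\frac{A_1P_1M}2\Bigl(4u(\emptyset)-\sum_{j\in H_c}u(\{j\})\Bigr),\qquad
 G_s(u)=s\sum_{K\subseteq W}q^Ku(K)-\Lambda(u),
\]
and the numbers $G_s^*=s(A_1P_0-A_0)+A_1P_1(Ms^2/2+s^3)$.

Let $u\in\Phi$, and put $\phi=c-2sz+s^2$ for the corresponding point $y$. By \eqref{eq:read}, we have $\Lambda(u)=A_1P_1Mc/2$ and
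\[
 G_s(u)-G_s^*=A_1P_1\bigl(s(c-s^2)-M\phi/2\bigr).
\]
By \eqref{eq:tangent}, we have $\phi\ge|z-s|$, so $c-s^2=\phi+2s(z-s)\le(1+2s)\phi$. Since $s(1+2s)<M/2$, we conclude that
\begin{equation}\label{eq:select}
 G_s\le G_s^*\ \text{ on }\Phi,\quad\text{with equality exactly when }(z,c)=(s,s^2).
\end{equation}

\emph{Step 3: arbitrary mechanisms.} The constraints on $(x,u)$ do not involve the $\alpha_i$, so we can consider a mechanism before choosing them. Fix $S$, and write $u_S(K)=u(S,K)$ and $\rho_j(K)=\rho_j(S,K)$. Where $D_K$ is defined, put
\[
 \zeta(K)=\begin{cases}D_K(u_S)+\sum_{j\in K}\rho_j(K)&\text{if }E=\emptyset,\\ D_K(u_S)&\text{if }E\neq\emptyset.\end{cases}
\]
In the first case $\zeta(K)=u_S(\emptyset)-u_S(K)-\sum_{j\in K}d_jx_j(S,K)$. So in both cases $\zeta(K)\ge0$, by \eqref{eq:ic} and $x\le1$. We call the nonnegative numbers
\[
 \rho_j(K)\quad(j\in K\subseteq W),\qquad \zeta(K)\quad(K\in\mathcal D),\qquad u_S(K)\quad(K\notin\cP)
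\]
the \emph{defects} at $S$, and let $\delta_S$ be the largest of them.

Replace the values of $u_S$ outside $\cP$ by zero. The resulting function violates each constraint in \eqref{eq:Phi} by at most $12\delta_S$. The value of $G_s$ changes by at most $2^{n+1}\delta_S$, because $\sum_Kq^K\le2$. By Lemma~\ref{lem:penalty} and \eqref{eq:select}, we can compute a positive integer $\Xi$ such that
\begin{equation}\label{eq:robust}
 G_s(u_S)\le G_s^*+\Xi\,\delta_S
\end{equation}
for all mechanisms and all $S$. Moreover, $u_S\in\Phi$ if $\delta_S=0$.

Choose a rational $\eta>0$, of polynomial length, such that $2^n\eta\le\eps$, all coefficients of $\eta\Lambda$ are at most $\eps^2$ in absolute value, and
\begin{equation}\label{eq:eta}
 \eta\,\Xi\le(\eps/2)^N/40 .
\end{equation}

\emph{Step 4: the values.} Put
\[
 b_i=2^{i-1}\eta\quad(i\in[n]),\qquad b_{e_0}=3,\qquad b_{e_1}=b_{e_2}=\frac1{2\eps},\qquad b_{e_3}=\frac\tau\eps .
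\]
We regard $\tau$ and the $b_j$ for free $j$ as unknowns, and choose $b_{e_4}$ last. Let $h(K)=2-b(K)$. Let $\kappa(K)$ be $1$ on $\cP$, $1/2$ on $\cT$, and $0$ elsewhere. For sets $J$ of free items define, by downward induction on $|J|$,
\begin{align*}
 h'(J)&=h(J)+\sum_{E\ne\emptyset}\kappa(J\cup E)\,q^E\,h(J\cup E),\\
 h''(J)&=h'(J)-\sum_{\text{free }j\notin J}q_j\,\lambda(J+j)&&(|J|\ge1),\\
 \lambda(J)&=-\kappa(J)\,h''(J)/(|J|-1)&&(|J|\ge2),\\
 h''(\emptyset)&=h'(\emptyset)+\sum_{|J|\ge2}q^J\lambda(J).
\end{align*}
Put $\lambda(K)=0$ for all other $K\subseteq W$. These are affine functions of the unknowns, and by (\ref{w:size}) they do not involve $b_{e_4}$. Since $\lambda$ vanishes outside $\cP\cup\cT$, the recursion has bounded depth, and the coefficients of $\lambda$ are bounded by $N^{O(1)}$. We require the following identity of linear forms in $u$:
\begin{equation}\label{eq:tune}
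 h''(\emptyset)\,u(\emptyset)+\sum_{\text{free }j}q_j\,h''(\{j\})\,u(\{j\})=-\eta\Lambda(u).
\end{equation}

In the sum defining $h'(J)$, the sets $E=\{e_1\},\{e_2\},\{e_3\}$ contribute $-1/2$, $-1/2$, $-\tau$, respectively, when $J\cup E\in\cP$. Everything else in that sum has small coefficients. By (\ref{w:steps}), up to affine functions with small coefficients,
\[
 h''(\emptyset)=1-\tau,\qquad h''(\{j\})=1-b_j,\qquad h''(\{j^*\})=\tfrac32-b_{j^*}\qquad(j\text{ light}).
\]
The coefficients of $\eta\Lambda$ remain small after division by $q_j$. So Lemma~\ref{lem:contraction} gives a solution of \eqref{eq:tune} with $\tau\approx1$, $b_j\approx1$ and $b_{j^*}\approx3/2$.

The sum of $q_i\alpha_i$ over all items except $e_4$ is now $\approx2$. Hence we can choose $b_{e_4}$, with $\eps b_{e_4}\approx1$, so that the number $\theta$ in \eqref{eq:theta} equals $2+(2^n-1)\eta$. This completes the instance. All its parameters are positive, and
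\begin{equation}\label{eq:tilt}
 \theta-b(L)=h(K)+\eta s\qquad\text{for the type }L=(S,K).
\end{equation}

We record some bounds. If $K$ contains a fixed item, then $h(K)\le-1$. Let $J\in\cP\cup\cT$ be a set of at least two free items. By (\ref{w:size}) and (\ref{w:steps}), there are three cases.
\begin{itemize}
\item If $J$ consists of two light items, then $h''(J)\approx2-2-\frac12=-\frac12$.
\item If $J$ consists of $k$ light items, $3\le k\le6$, then $h''(J)\approx2-k$ or $h''(J)\approx\frac32-k$.
\item If $J$ consists of a heavy and a light item, then $h''(J)\approx2-\frac52=-\frac12$.
\end{itemize}
In each case $-h''(J)/(|J|-1)\in[0.49,0.91]$, so $\lambda(J)\in[0.24,0.91]$. A set $J$ of free items outside $\cP\cup\cT$ contains five light items, or a heavy item and another item. For such a set $h''(J)=h(J)\le-0.49$. Finally, $\alpha_j\ge0.99$ for all $j\in W$.

\emph{Step 5: the revenue.} By Lemma~\ref{lem:ddt}(a) and \eqref{eq:tilt}, the revenue of any mechanism is at most $C_0+p_0\sum_ST_S$, where
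\[
 T_S=\sum_{K\subseteq W}q^K\Bigl((h(K)+\eta s)\,u_S(K)-\sum_{j\in K}\alpha_j\rho_j(K)\Bigr).
\]
Equality holds for the mechanisms of Lemma~\ref{lem:ddt}(b). We rewrite $T_S$ in two steps. For each $K=J\cup E$ with $E\ne\emptyset$, substitute
\[
 u_S(K)=\kappa(K)\bigl(u_S(J)-d(E)+\zeta(K)\bigr)+(1-\kappa(K))\,u_S(K)
\]
in the term $h(K)u_S(K)$. Then, for each set $J$ of at least two free items, add the quantity
\[
 q^J\lambda(J)\Bigl(D_J(u_S)+\sum_{j\in J}\rho_j(J)-\zeta(J)\Bigr),
\]
which is zero. Leaving aside the terms with $\eta s$, the coefficient of $u_S(J)$ becomes $q^Jh''(J)$ for $|J|\le1$, and $q^J(1-\kappa(J))h''(J)$ for $|J|\ge2$. By \eqref{eq:tune}, we obtain
\begin{equation}\label{eq:T}
 T_S=C_1+\eta\,G_s(u_S)-\Delta_S,
\end{equation}
where $C_1=-\sum_{K=J\cup E}\kappa(K)q^Kh(K)d(E)$ and
\begin{align*}
 \Delta_S={}&\sum_{K\subseteq W}q^K\sum_{j\in K}(\alpha_j-\lambda(K))\,\rho_j(K)\\
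 &+\sum_{K=J\cup E,\ E\ne\emptyset}q^K\,|h(K)|\,\bigl(\kappa(K)\zeta(K)+(1-\kappa(K))\,u_S(K)\bigr)\\
 &+\sum_{J\text{ free},\ |J|\ge2}q^J\bigl(\lambda(J)\zeta(J)+(1-\kappa(J))\,|h''(J)|\,u_S(J)\bigr).
\end{align*}
By the bounds at the end of Step~4, $\Delta_S$ is a linear combination of the defects at $S$ in which every defect has coefficient at least $(\eps/2)^N/20$. So $\Delta_S\ge2\eta\,\Xi\,\delta_S$ by \eqref{eq:eta}. With \eqref{eq:robust}, this gives
\begin{equation}\label{eq:final}
 T_S\le C_1+\eta\,G_s^*-\eta\,\Xi\,\delta_S .
\end{equation}
Define
\[
 R=C_0+p_0\sum_{s=0}^{2^n-1}(C_1+\eta\,G_s^*).
\]
This is computable in polynomial time, because $C_1$ has polynomially many nonzero terms and $G_s^*$ is a cubic polynomial in $s$. Assertion (a) follows from \eqref{eq:final}.

For (b), suppose that the revenue is $R$. By \eqref{eq:final}, all defects vanish, so $u_S\in\Phi$ for every $S$. By \eqref{eq:T}, we have $G_s(u_S)=G_s^*$. Hence, by \eqref{eq:select}, the point $y(S)\in\cC$ obtained from $u_S$ has $(o,z,c)=(1,s,s^2)$. Its visible coordinates are $v(S)=u(S,H_v)$. These are nondecreasing in $S$, because enlarging $S$ removes low items. So $y$ is a solution. The defects $\rho_{e_0}(H_v+e_0)$ and $u_S(H_v+e_0)$ vanish and $d_{e_0}=1$, so $x_{e_0}(S,H_v+e_0)=v(S)$.

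For (c), take the pairs of (\ref{w:complete}), and put $u(S,K)=\max\{0,P-w(K)\}$ with $P$ and $w$ evaluated at $S$. For each $K$, this function of $S$ is nondecreasing and supermodular, with values in $[0,2P_0]$. For $j\in W\setminus K$, we have
\[
 u(S,K)-u(S,K+j)=\min\{u(S,K),\,w_j(S)\}.
\]
This difference lies in $[0,d_j]$, and it does not decrease when another item becomes high. So $u$, as a function of the type, satisfies the hypotheses of Lemma~\ref{lem:ddt}(b). In the resulting mechanism all defects vanish, and $G_s(u_S)=G_s^*$ by \eqref{eq:read} and \eqref{eq:select}. By \eqref{eq:T}, its revenue is $R$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:revenue} and \ref{thm:allocation}}\label{sec:finish}

Let $\cL\in\EXP$ and let $X$ be an input. Lemma~\ref{lem:cube} with $m=0$ gives a cube program that has a regular solution, and in which every solution has $v(S)=\cL(X)$ for all $S$.

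\begin{proof}[Proof of Theorem~\ref{thm:revenue}]
The problem is in $\EXP$, since $\OPT$ is the value of a linear program of exponential size. For hardness, add the equation $v=o$ to the cube program. This preserves \eqref{eq:tangent}. The new program has a regular solution if $X\in\cL$, and no solution otherwise. Apply Lemma~\ref{lem:instance}. If it reports that there is no regular solution, output a fixed negative instance. Otherwise, $\OPT\ge R$ holds if and only if $X\in\cL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allocation}]
Apply Lemma~\ref{lem:instance} to the program without the added equation. By (c), the optimal mechanisms are those of revenue $R$. By (b), each of them gives the item $e_0$ to the type $(\emptyset,H_v+e_0)$ with probability $\cL(X)$.
\end{proof}

\section{Other Versions of the Problem}\label{sec:other}

\subsection{Size of optimal mechanisms}

Theorem~\ref{thm:allocation} leaves room for a seller who spends a long time on each instance and ends up with a mechanism that is quick to run. We now show that such mechanisms are unlikely to exist. Say that a randomized Boolean circuit \emph{implements} a mechanism if, given a type $L$, it outputs a set that contains each item $i$ with probability within $|I|^{-3}$ of $x_i(L)$.

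\begin{theorem}\label{thm:circuits}
Suppose that every instance has an optimal mechanism implemented by a circuit of size polynomial in the length of the instance. Then $\EXP\subseteq\Ppoly$.
\end{theorem}

\begin{proof}
Let $\cL\in\EXP$ and fix an input length $m$. Apply Lemma~\ref{lem:cube} with the empty string $X$, and then Lemma~\ref{lem:instance}. This gives one instance, of length polynomial in $m$. For $Y\in\{0,1\}^m$, let $S\subseteq[m]$ be the set with indicator string $Y$. Every optimal mechanism has
\[
 x_{e_0}(S,H_v+e_0)=\frac{|S|^2+\cL(Y)}{m^2+1}.
\]
Since $|I|\ge m+5$, the error of the circuit is at most $1/(15(m^2+1))$. Polynomially many runs therefore determine $\cL(Y)$ with error probability less than $2^{-m}$. As in Adleman's argument \cite{Adleman}, some choice of the random bits works for all $Y$.
\end{proof}

\subsection{Larger supports and several buyers}

Suppose that there are any number of additive buyers, and that all values are independent with explicitly listed finite marginals. The optimal revenue is still the value of a linear program of exponential size, whether truthful reporting is required to be a Bayesian equilibrium or a dominant strategy. For one buyer, both requirements reduce to \eqref{eq:problem}. By Theorem~\ref{thm:revenue}, the revenue threshold problem is therefore $\EXP$-complete under either requirement.

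Our construction uses a different marginal for each item. It does not determine the complexity of the case of one buyer with identically distributed values, which is the third row of Table~\ref{table}.

\begin{thebibliography}{99}
\small
\bibitem{Adleman} L.~Adleman. Two theorems on random polynomial time. In \emph{Proc.\ FOCS}, 1978.

\bibitem{BILW} M.~Babaioff, N.~Immorlica, B.~Lucier and S.~M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. In \emph{Proc.\ FOCS}, 2014.

\bibitem{BFMP} Yu.~Bogomolov, S.~Fiorini, A.~Maksimenko and K.~Pashkovich. Small extended formulations for cyclic polytopes. \emph{Discrete \& Computational Geometry} 53, 2015.

\bibitem{CDW} Y.~Cai, C.~Daskalakis and S.~M. Weinberg. An algorithmic characterization of multi-dimensional mechanisms. In \emph{Proc.\ STOC}, 2012.

\bibitem{CDOPSY} X.~Chen, I.~Diakonikolas, A.~Orfanou, D.~Paparas, X.~Sun and M.~Yannakakis. On the complexity of optimal lottery pricing and randomized mechanisms. In \emph{Proc.\ FOCS}, 2015.

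\bibitem{CMPY} X.~Chen, G.~Matikas, D.~Paparas and M.~Yannakakis. On the complexity of simple and optimal deterministic mechanisms for an additive buyer. In \emph{Proc.\ SODA}, 2018. arXiv:1702.07032.

\bibitem{DDT} C.~Daskalakis, A.~Deckelbaum and C.~Tzamos. The complexity of optimal mechanism design. In \emph{Proc.\ SODA}, 2014. arXiv:1211.1703.

\bibitem{DW} C.~Daskalakis and S.~M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. In \emph{Proc.\ EC}, 2012.

\bibitem{DLR} D.~Dobkin, R.~J. Lipton and S.~Reiss. Linear programming is log-space hard for P. \emph{Information Processing Letters} 8, 1979.

\bibitem{HS} J.~Hartmanis and R.~E. Stearns. On the computational complexity of algorithms. \emph{Transactions of the AMS} 117, 1965.

\bibitem{JL} N.~D. Jones and W.~T. Laaser. Complete problems for deterministic polynomial time. \emph{Theoretical Computer Science} 3, 1976.

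\bibitem{KP} V.~Kaibel and K.~Pashkovich. Constructing extended formulations from reflection relations. In \emph{Proc.\ IPCO}, 2011.

\bibitem{LLW} B.~Liu, Z.~Liu and Z.~Wang. Optimal multi-item auctions with i.i.d.\ values. arXiv:2610.11051, 2026.

\bibitem{MM} O.~L. Mangasarian and R.~R. Meyer. Nonlinear perturbation of linear programs. \emph{SIAM Journal on Control and Optimization} 17, 1979.

\bibitem{Myerson} R.~B. Myerson. Optimal auction design. \emph{Mathematics of Operations Research} 6, 1981.

\bibitem{Schrijver} A.~Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
\end{thebibliography}

\end{document}
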